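# A near-logarithmic approximation for multicommodity multicast in all graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

In multicommodity multicast we are given an undirected graph and $k$ source–destination pairs. We seek a shortest sequence of matchings that carries every source's message to its destination. We give a randomized $O(\log k\log\log k)$-approximation for arbitrary graphs. The best previous ratios were $2^{\tilde O(\sqrt{\log k})}$ for general graphs and $O(\log^3k\,\log n/\log\log n)$ for $n$-vertex planar and minor-free graphs. We also show that the multicommodity poise linear program has integrality gap $(\log k)^{1+o(1)}$.

## 1. Introduction

Let $G$ be an undirected graph on $n$ vertices with $k$ *demand pairs* $\{s,t\}$. Each pair consists of two distinct vertices in the same component. The endpoints of the pairs are the *terminals*.

A *schedule* is a sequence of matchings, called *rounds*. In each round, matched vertices exchange everything they know. Write $u\to_S v$ if, after schedule $S$, vertex $v$ has the message that started at $u$. In particular $u\to_S u$ always holds. Let $\mathrm{OPT}$ be the minimum length of a schedule that delivers each source's message to its destination. Our schedules serve every pair in both directions, so we treat the pairs as unordered and distinct.

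The *poise* of a subgraph is its maximum degree plus the largest distance in it between the ends of a demand pair. Let $P$ be the minimum poise. The edges of a feasible schedule of length $T$ form a subgraph of poise at most $2T$, so $2\le P\le 2\,\mathrm{OPT}$.

The *poise LP* of [1] has a variable $x_e\ge0$ for each edge and a probability distribution on $s$–$t$ paths for each pair. Its constraints are:

- each distribution uses each edge $e$ with probability at most $x_e$;
- $\sum_{e\ni v}x_e\le L_1$ for each vertex $v$;
- each distribution has expected path length at most $L_2$.

Its value $L$ is the minimum of $L_1+L_2$. Thus $2\le L\le P$.

### Previous results

For a single source, the work of Ravi [3] and of Bar-Noy, Guha, Naor and Schieber [4] led to the $O(\log k/\log\log k)$-approximation of Elkin and Kortsarz [5].

Nikzad and Ravi [2] introduced the multicommodity problem and obtained the ratio $2^{\tilde O(\sqrt{\log k})}$. Iglesias, Rajaraman, Ravi and Sundaram [1] obtained $O(\log^3k\,\log n/\log\log n)$ for planar graphs and for graphs excluding a fixed minor. They also bounded the integrality gap of the poise LP by $O(\log k)$ in the single-source case.

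To my knowledge these multicommodity bounds have not been improved, and no polylogarithmic ratio was known for general graphs. The recent results of Kamali and Seyed-Javadi [6] concern single-source problems.

### New results

Logarithms are to base 2 unless indicated otherwise.

**Theorem 1.** There is a Las Vegas algorithm with expected polynomial running time that, on any undirected graph, returns a feasible schedule of length
$$O\!\left(P\,\lambda\,\log^2(2\min\{\lambda,P\})\right),\qquad\text{where }\lambda=1+\frac{\log k}{\log P}.$$
In particular, multicommodity multicast and minimum poise both have $O(\log k\log\log k)$-approximations.

**Theorem 2.** The returned schedule also has length $O(L\log k\,(\log\log k)^2)$. The integrality gap of the multicommodity poise LP is $O(\log k\,(\log\log k)^2)$ and $\Omega(\log k/\log\log k)$.

Theorem 1 removes the planarity assumption from the main theorem of [1], removes its dependence on $n$, and saves almost three logarithmic factors. The ratio is within $O((\log\log k)^2)$ of the best known single-source ratio, which we do not improve. The hidden constants are very large and have not been optimized.

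### The idea

We give each terminal a *mass*, and define its *value* as the largest mass it has heard from. A value cannot exceed the total mass. So it suffices to make the values of unfinished pairs grow faster than the total mass.

Suppose the pairs can be routed with congestion $g^{O(1)}$. We gather the terminals into groups of size polynomial in $g$. There are two cases for a group.

- The partners of its members have many different heaviest informants. Boosting a few random masses then lets the group gain a factor $g$.
- Many of the partners share a heaviest informant. One pair can then represent many others, and the representatives have much smaller congestion.

We recurse twice on the representatives, with $\sqrt g$ in place of $g$. The recursion has depth $O(\log\log k)$. Each step may fail on a small weighted fraction of the pairs, and a potential function absorbs these failures.

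Several ingredients come from earlier work. Lemma 3 uses the random delays of Leighton, Maggs and Rao [7]. Lemma 5 adapts the packing-and-matching method of [5, 2]. The random boosting is modelled on Baswana–Sen cluster sampling [8]. The growth argument was suggested by Haeupler's gossip analysis [9], and the repeated squaring by superclustering in spanners, as in [10]. The proofs use only integrality of network flows and the algorithmic local lemma.

## 2. Preliminaries

Fix an integer $\beta\ge10^4$ and put $B=\beta^{72}$. A simple path is *short* if it has at most $B$ edges. Until Section 5 we assume the following.

> **(H)** There are numbers $x_e\ge0$ with $\sum_{e\ni v}x_e\le B$ for every vertex $v$, such that each demand pair has a distribution on short paths between its ends that uses each edge $e$ with probability at most $x_e$.

The algorithm does not need to know $x$ or the distributions.

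A *request* $o=(s_o,t_o)$ is an oriented demand pair, and $s_o$ is its *source*. A *routing* of a family of requests or pairs assigns to each a short path between its ends. Its *congestion* is the largest number of these paths through one vertex.

A schedule $S$ *connects* a set $A$ of requests if $s_o\to_S s_{o'}$ for all $o,o'\in A$. Weights are always positive, and $\operatorname{peak}(A)$ is the largest weight of a member of $A$.

**Local lemma (Moser–Tardos [11]).** Consider finitely many bad events determined by independent random variables. Suppose each has probability at most $p$ and shares variables with at most $\Delta$ bad events, itself included, where $\Delta\ge2$ and $ep\Delta\le1$. Then resampling finds an assignment avoiding all bad events. The expected number of resamplings is at most the number of events.

**Lemma 3 (scheduling).** Given a routing of congestion at most $\sqrt B$, we can find a schedule $S$ of at most $38B$ rounds with $t_o\to_S s_o$ for every routed request $o$.

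*Proof.* Give each request an independent uniform delay in $\{1,\dots,B\}$. Its packet appears at $t_o$ at that time, moves one edge of its path per step, and disappears after reaching $s_o$.

For a vertex $v$ and a time $\tau\le2B$, the bad event is that at least six packets are at $v$ at time $\tau$. It has probability at most $(\sqrt B/B)^6=B^{-3}$. It depends on at most $\sqrt B$ delays, and each delay affects at most $(B+1)2B\le4B^2$ events. The local lemma therefore applies.

When no bad event occurs, the edges crossed in any one step form a graph of maximum degree at most 10. Greedy edge colouring splits this graph into 19 matchings. There are at most $2B$ steps. ∎

**Lemma 4 (representatives).** Suppose a family is routed with congestion at most $\Lambda$, and we are given disjoint subfamilies, each with at least $\theta$ members. Let $\Lambda,\Lambda',\theta$ be integers with
$$\Lambda,\Lambda'\ge\beta,\qquad \theta\le\Lambda^2,\qquad \theta\Lambda'\ge3\Lambda^{1.01}.$$
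Then we can choose one member of each subfamily so that the chosen paths have congestion at most $\Lambda'$.

*Proof.* Keep exactly $\theta$ members of each subfamily, and choose one uniformly and independently. The probability that a given vertex lies on at least $\Lambda'$ chosen paths is at most
$$\binom{\Lambda}{\Lambda'}\theta^{-\Lambda'}\le\left(\frac{e\Lambda}{\theta\Lambda'}\right)^{\Lambda'}\le\Lambda^{-0.01\beta}\le\Lambda^{-100}.$$
This event shares variables with at most $\Lambda\theta(B+1)\le\Lambda^{76}$ such events. Apply the local lemma. ∎

## 3. Grouping requests

Put $b=\beta^3$. Assumption (H) is used only in the next lemma.

**Lemma 5.** Given $m$ requests, we can find:

1. a subfamily $I$ with a routing of congestion at most $b$;
2. a rooted forest $F\subseteq G$ with at most $m/b$ trees that contains the source of every request outside $I$;
3. a schedule of at most $7B$ rounds that broadcasts from the roots along $F$, using each edge of $F$ once.

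The forest and the routing together use at most $6Bm$ vertices.

*Proof.* Start with $G'=G$ and repeat the following step while possible. Find a vertex $v$ of $G'$ and $b$ requests whose sources lie in $G'$ within $G'$-distance $2B$ of $v$. In a breadth-first tree from $v$, take the union of the paths to these sources. Call this tree a *core*, root it at $v$, and delete its vertices from $G'$.

Each request is used at most once, so there are at most $m/b$ cores. Let $X$ be the set of deleted vertices. At the end,

$(*)$ for every $v\in G'$, fewer than $b$ requests have their source within $G'$-distance $2B$ of $v$.

Let $I$ consist of the requests that have a short path in $G'$, and route them on such paths. By $(*)$, the congestion is less than $b$.

Call a request *stranded* if it is not in $I$ and its source is in $G'$. Every short path for a stranded request meets $X$. Let $U$ be the set of sources of stranded requests. Let $N\subseteq U$ be a maximal subset whose pairwise $G'$-distances exceed $2B$.

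For each $u\in N$, take a stranded request with source $u$ and draw its path from (H). Let $z$ be the first vertex of the path in $X$, and let $y$ be its predecessor. Then $y$ lies in the $G'$-ball of radius $B$ around $u$. These balls are disjoint, so a given edge $yz$ can arise for only one $u$. Hence the expected number of vertices $u\in N$ sent to a given $z\in X$ is at most $\sum_{e\ni z}x_e\le B$.

By integrality of flows, we can therefore compute for each $u\in N$ an edge $y_uz_u$, with $\operatorname{dist}_{G'}(u,y_u)\le B$ and $z_u\in X$, such that each vertex of $X$ is chosen at most $B$ times.

Grow a breadth-first forest from $N$ in $G'$. Every vertex of $U$ has depth at most $2B$. The vertex $y_u$ lies in the tree of $u$, because $u$ is its unique nearest vertex of $N$. Let $T_u$ be the minimal subtree of that tree containing $y_u$ and all of the tree's vertices in $U$. Root $T_u$ at $y_u$. It has depth at most $3B$, and by $(*)$ it has at most $b$ leaves. Form $F$ by attaching each $T_u$ to a core through the edge $y_uz_u$.

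A tree with depth at most $d$ and at most $b$ leaves can be informed in $d+b$ rounds. Indeed, let each vertex call its children consecutively. Along any path from the root, the numbers of children minus one sum to at most $b-1$.

So we inform the cores in $2B+b$ rounds, the vertices $y_u$ in $B$ more, and the trees $T_u$ in $3B+b$ more. The total is at most $7B$.

Finally, $F$ has depth at most $5B+1$, and each of its leaves is the source of a request outside $I$. Thus each request accounts for at most $6B$ vertices. ∎

We next extend this to weighted requests.

**Lemma 6.** Given requests of total weight $W$, we can find a subfamily routed with congestion at most $\beta^4$, and a partition of the other requests into groups $A$ with
$$\sum_A\operatorname{peak}(A)\le W/\beta .$$
We can also find one schedule of $O(B)$ rounds that connects every group.

*Proof.* For $i\in\mathbb Z$, let class $i$ consist of the $m_i$ requests with weight in $[\beta^i,\beta^{i+1})$. Then $\sum_i m_i\beta^i\le W$. Apply Lemma 5 to each nonempty class, obtaining $I_i$, $F_i$, and the set $Y_i$ of vertices they use.

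Put $r=148$ and $Z_i=\bigcup_{j\ge i+r}Y_j$. For each class $i$:

- delete from $F_i$ all edges incident to $Z_i$;
- group the requests outside $I_i$ by the component of the remaining forest that contains their source;
- remove from $I_i$ each request whose path meets $Z_i$, and make it a singleton group.

The forest $F_i$ has maximum degree at most $7B$. So class $i$ has at most
$$m_i/b+(7B+b)|Z_i|\le m_i/b+48B^2\sum_{j\ge i+r}m_j$$
groups. Multiplying by $\beta^{i+1}$ and summing over $i$ gives
$$\sum_A\operatorname{peak}(A)\le \beta^{-2}W+96B^2\beta^{1-r}W=(\beta^{-2}+96\beta^{-3})W\le W/\beta.$$

For distinct classes that are congruent modulo $r$, the remaining edges and paths share no vertex. Hence the remaining paths have total congestion at most $rb\le\beta^4$.

Restrict the broadcast schedule of $F_i$ to its remaining edges. In each component it broadcasts from the top vertex. Running it backwards and then forwards therefore connects all groups of class $i$. Classes that are congruent modulo $r$ can run simultaneously, so $14rB$ rounds suffice. ∎

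**Lemma 7.** Let requests of total weight $W$ be linearly ordered, and let $\ell\ge1$ be an integer. We can partition them into groups, each declared *open* or *closed*, with the following properties. Here the *head* of a group is its first member.

1. The peaks of the open groups sum to at most $W/\beta^\ell$.
2. The heads of the closed groups are covered by $\ell$ routings, each of congestion at most $\beta^4$.
3. One schedule of $O(\ell B)$ rounds connects every group.

*Proof.* Start with open singleton groups and perform $\ell$ stages. In stage $j$, apply Lemma 6 to the heads of the open groups, giving each head the peak of its group as its weight. Close the groups whose heads are routed. Merge the groups whose heads are grouped together. Each stage divides the sum of the open peaks by at least $\beta$. This proves (1) and (2).

Let $S_j$ be the schedule from stage $j$. By induction, $S_1\cdots S_j$ carries information from the source of each request to the source of its current head, and $S_j\cdots S_1$ carries it back. So $S_1\cdots S_\ell S_\ell\cdots S_1$ satisfies (3). ∎

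The recursion uses the following two consequences.

**Lemma 8 (route or group).** Given requests of total weight $W$ and $D=\beta^\ell$ with $\ell\ge1$, we can find a subfamily $R$ routed with congestion at most $D\ell\beta^4$, and a partition of the rest into groups whose peaks sum to at most $2W/D$. One schedule of $O(\ell B)$ rounds connects every group.

*Proof.* Order the requests by nonincreasing weight and apply Lemma 7. The weight of each head is then the peak of its group. If the heads of the closed groups weigh at most $W/D$ in total, stop and output the current groups. Otherwise move these heads to $R$, discard the grouping, and restart on the remaining requests.

Here $W$ always denotes the original total weight, so there are fewer than $D$ restarts. Each adds at most $\ell\beta^4$ to the congestion of $R$. ∎

**Lemma 9 (priority delivery).** Let linearly ordered requests of total weight $W$ be routed with congestion at most $\Lambda=\beta^\ell$, where $\ell\ge1$. We can find a schedule $S$ of $O(\ell B)$ rounds and an exceptional subfamily of weight at most $W/\Lambda$ with the following property. For every non-exceptional request $o$, some request $o'$ no later than $o$ satisfies $t_{o'}\to_S s_o$.

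*Proof.* Apply Lemma 7 with parameter $3\ell$. In each open group, declare the first $\Lambda^2$ members exceptional, or all members if there are fewer. Their total weight is at most $\Lambda^2W/\Lambda^3$.

In each open group with at least $\Lambda^2$ members, choose a representative among the first $\Lambda^2$. By Lemma 4, the chosen paths can be made to have congestion at most $\beta$. In each closed group, let the head be the representative.

The representatives are covered by $3\ell+1$ routings, each of congestion at most $\sqrt B$. Schedule these in turn by Lemma 3, and then connect the groups. For each non-exceptional $o$, take $o'$ to be the representative of its group. ∎

## 4. The recursion

### States and solvers

A *state* consists of a schedule $\Sigma$ and a mass $\mu(z)\ge1$ for each terminal $z$. Let $M=\sum_z\mu(z)$. A state changes only by appending rounds to $\Sigma$ and by increasing masses. For a terminal $v$ and a pair $p=\{s,t\}$, define
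$$\operatorname{val}(v)=\max\{\mu(z):z\to_\Sigma v\},\qquad \operatorname{val}(p)=\min\{\operatorname{val}(s),\operatorname{val}(t)\}.$$

Terminals $u$ and $v$ are *linked* if some terminal $z$ satisfies $z\to_\Sigma u$ and $z\to_\Sigma v$. A pair is *$j$-linked* if its ends are joined by a chain of at most $j$ links. We use three facts.

- **(F1)** Values never decrease, and links persist.
- **(F2)** Suppose $u,v$ are terminals with $u\to_Sv$, and we append $S$. Then $u$ and $v$ become linked, and the new value of $v$ is at least the value of $u$ just before the append.
- **(F3)** Let $\Sigma^{-1}$ be $\Sigma$ in reverse order. Then $(\Sigma^{-1}\Sigma)^j$ serves every $j$-linked pair in both directions, because $z\to_\Sigma u$ implies $u\to_{\Sigma^{-1}}z$.

**Definition.** A *$(\Lambda,\varepsilon,\kappa,j,T)$-solver* takes a state, a set $Q$ of demand pairs with weights $w_p$ of total $W$, and a routing of $Q$ with congestion at most $\Lambda$. It appends at most $T$ rounds, multiplies $M$ by at most $\kappa$, and guarantees
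$$\sum_{\substack{p\in Q\\ p\text{ not }j\text{-linked afterwards}}}w_p\,\frac{\operatorname{val}_{\rm before}(p)}{\operatorname{val}_{\rm after}(p)}\le\varepsilon W .$$

**Lemma 10 (squaring).** A $(\Lambda,\varepsilon,\kappa,j,T)$-solver yields a $(\Lambda,\varepsilon^2,\kappa^2,j,2T)$-solver.

*Proof.* Run the solver once. Run it again on the pairs that are not yet $j$-linked, with the weights $w_p\operatorname{val}_{\rm before}(p)/\operatorname{val}_{\rm after}(p)$ from the first run. These weights total at most $\varepsilon W$, and the two value ratios telescope. ∎

The next lemma is the main step.

**Lemma 11 (thinning).** Let $g=\beta^\ell$ with $\ell\ge1$, and let $a\in\{24,36\}$. A $(g^{a/2+6},\varepsilon,\kappa,j,T)$-solver yields a
$$\big(g^a,\ \ 2\varepsilon+10/g,\ \ 2\kappa,\ \ j+2,\ \ T+O(\ell B)\big)\text{-solver}.$$

*Proof.* A subscript $0$ refers to the input state. Replace each pair $p$ by its two orientations, each with weight $w_p$. Write $p(o)$ for the pair underlying a request $o$. The requests have total weight $W'=2W$ and inherit a routing of congestion at most $2g^a$.

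The *colour* $c(o)$ of a request is a terminal attaining the initial value of its far end. That is,
$$c(o)\to_{\Sigma_0}t_o,\qquad \mu_0(c(o))=\operatorname{val}_0(t_o)\ge\operatorname{val}_0(p(o)).\tag{1}$$
Colours stay fixed throughout this call.

**Step 1: form groups.** Apply Lemma 8 with $D=g^{a/2}$. The resulting family $R$ has congestion at most $g^{a/2}\cdot18\ell\beta^4\le g^{a/2+5}$. The peaks of the groups sum to at most $2W'/g^{a/2}$. Let $S$ be the schedule that connects the groups.

In each group, sort the distinct colours by nonincreasing $\mu_0$. Call the first $g^3$ colours *leading* for that group, or all of them if there are fewer. A *cell* consists of all requests of one group that have one given leading colour. A grouped request that lies in no cell is *trailing*.

**Step 2: raise the values of trailing requests.** Mark each terminal independently with probability $g^{-2}$, and multiply the masses of the marked terminals by $g$. Call a group *unlucky* if it has trailing requests but no marked leading colour.

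The expected increase in $M$ is at most $M_0/g$. A group with trailing requests has exactly $g^3$ leading colours, so it is unlucky with probability at most $e^{-g}\le g^{-2}$. By Markov's inequality, with probability at least $1-2/g$ both of the following hold:

- $M\le2M_0$;
- the trailing requests in unlucky groups weigh at most $W'/g$.

Redraw the marking, starting again from $\mu_0$, until both hold.

From each group $A$ that has trailing requests and is not unlucky, select a request $o_A$ whose colour is leading and marked. Give $o_A$ the total weight of the trailing requests of $A$. Order the selected requests by nonincreasing new mass of their colours, and apply Lemma 9 with $\Lambda=g^{37}$. Append the resulting schedule, and then append $S$.

The trailing requests in groups whose selected request is exceptional weigh at most $W'/g$.

Now suppose $o_A$ is not exceptional, and let $o\in A$ be trailing. The appended rounds carry information from $t_{o'}$ to $s_{o_A}$ and then to $s_o$, for some selected $o'$ no later than $o_A$. Therefore
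$$\operatorname{val}(s_o)\ge\mu(c(o'))\ge\mu(c(o_A))=g\,\mu_0(c(o_A))\ge g\,\mu_0(c(o))\ge g\operatorname{val}_0(p(o)).\tag{2}$$

**Step 3: recurse on representatives.** Put $\theta=g^{a/2-4}$, and call a cell *small* if it has fewer than $\theta$ members. Each group has at most $g^3$ cells. So the requests in small cells weigh at most
$$g^3\theta\cdot 2W'/g^{a/2}=2W'/g.$$

Choose a representative from every other cell by Lemma 4, with $\Lambda=2g^a$ and $\Lambda'=g^{a/2+5}$. The lemma applies because $\theta\Lambda'=g^{a+1}\ge3(2g^a)^{1.01}$. A representative *represents* all members of its cell. Each request of $R$ represents itself.

Let $Q'$ be the set of pairs underlying the representatives, including those in $R$. Give each $q\in Q'$ the total weight of the requests represented by its orientations. Then $Q'$ has total weight at most $W'$ and a routing of congestion at most $2g^{a/2+5}\le g^{a/2+6}$. Run the given solver on $Q'$, and then append $S$ again.

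**Analysis.** The bounds on mass and length are immediate. Let subscripts $1$, $2$ and $3$ denote the states just before the inner call, just after it, and at the end.

Define the *cost* of a request $o$ to be $0$ if $p(o)$ is $(j+2)$-linked at the end, and
$$w_o\,\operatorname{val}_0(p(o))/\operatorname{val}_3(s_o)$$
otherwise. By (F1), the cost is at most $w_o$. The value $\operatorname{val}_3(p)$ is attained at the source of one of the two orientations of $p$. Hence the sum in the definition of a solver is at most the total cost.

Let $o$ be represented by $\rho$, and put $q=p(\rho)$. We claim:

(i) if $q$ is $j$-linked in state 2, then $p(o)$ is $(j+2)$-linked in state 3;

(ii) $\operatorname{val}_1(q)\ge\operatorname{val}_0(p(o))$ and $\operatorname{val}_3(s_o)\ge\operatorname{val}_2(q)$.

If $o\in R$, then $\rho=o$ and both claims follow from (F1). Otherwise $o$ and $\rho$ have the same group and the same colour. The schedule $S$ links $s_o$ with $s_\rho$, and the common colour links $t_\rho$ with $t_o$. This proves (i).

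For (ii), the first copy of $S$ gives $\operatorname{val}_1(s_\rho)\ge\operatorname{val}_0(s_o)$. By (1), $\operatorname{val}_1(t_\rho)\ge\operatorname{val}_0(t_\rho)=\operatorname{val}_0(t_o)$. Together these give the first inequality. The second copy of $S$ gives $\operatorname{val}_3(s_o)\ge\operatorname{val}_2(s_\rho)\ge\operatorname{val}_2(q)$.

By (i), (ii) and the guarantee of the inner solver, the represented requests cost at most $\varepsilon W'$ in total. Every request falls in one of the following rows.

| Requests | Total cost at most |
|---|---|
| represented | $\varepsilon W'$ |
| in small cells | $2W'/g$ |
| trailing, in unlucky groups | $W'/g$ |
| trailing, with $o_A$ exceptional | $W'/g$ |
| other trailing requests, by (2) | $W'/g$ |

The sum is $(\varepsilon+5/g)W'=(2\varepsilon+10/g)W$. ∎

**Lemma 12.** Let $g_i=\beta^{2^i}$. For every $i\ge0$ there is a
$$\big(g_i^{36},\ \ g_i^{-1/2}/8,\ \ g_i^{1/4},\ \ 4i+1,\ \ O((i+1)2^iB)\big)\text{-solver}.$$

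*Proof.* Since $g_0^{36}=\sqrt B$, Lemma 3 gives a $(g_0^{36},0,1,1,38B)$-solver.

Given the solver for $i$, square it by Lemma 10. The result accepts congestion $g_i^{36}=g_{i+1}^{18}$. Now apply Lemma 11 with $g=g_{i+1}$, first with $a=24$ and then with $a=36$. The new solver accepts congestion $g_{i+1}^{36}$, and its other parameters satisfy
$$\varepsilon_{i+1}=4\varepsilon_i^2+30/g_{i+1},\qquad \kappa_{i+1}=4\kappa_i^2,\qquad j_{i+1}=j_i+4,\qquad T_{i+1}=2T_i+O(2^iB).$$

If $\varepsilon_i\le g_i^{-1/2}/8$, then
$$\varepsilon_{i+1}\le g_i^{-1}\left(\tfrac1{16}+\tfrac{30}{g_i}\right)\le g_i^{-1}/8=g_{i+1}^{-1/2}/8.$$
The other recurrences give $\kappa_i=4^{2^i-1}\le g_i^{1/4}$, $j_i=4i+1$ and $T_i=O((i+1)2^iB)$. ∎

## 5. Proofs of the theorems

We run the algorithm in one of two settings, each with a parameter $\Gamma$.

**Integral setting: $B\ge P$ and $\Gamma=\min\{k,(B+1)^{2B+1}\}$.** Let $H^*$ be a subgraph of minimum poise, and fix a short path in $H^*$ for each pair. These paths and the indicator vector of $H^*$ satisfy (H).

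**Fractional setting: $B\ge2L$ and $\Gamma=k$.** Take an optimal LP solution. By Markov's inequality, each random path is short with probability at least $1/2$. Conditioning on this event and doubling $x$ gives (H).

Let $h\ge0$ be the least integer with $g_h\ge\Gamma$, and put $J=4h+1$.

**Lemma 13.** In either setting, given demand pairs of total weight $W$, we can route all but weight $W/g_h$ of them with congestion at most $\Lambda=g_h^{36}$.

*Proof.* Process the pairs by nonincreasing weight. Call a vertex *full* if it already lies on $\Lambda$ chosen paths. Route the current pair on a short path avoiding the full vertices if there is one, and reject it otherwise.

If $\Gamma=k$, no pair is rejected. So assume that we are in the integral setting with $\Gamma=(B+1)^{2B+1}$.

Charge each rejected pair $p$ to a vertex $v$ of its $H^*$-path that was full when $p$ was rejected. Then $w_p\le W_v/\Lambda$, where $W_v$ is the total weight routed through $v$. A ball of radius $B$ in $H^*$ has at most $(B+1)^B$ vertices, so at most $(B+1)^{2B}$ pairs are charged to $v$. Since $\sum_vW_v\le(B+1)W$, the rejected weight is at most $\Gamma W/\Lambda\le W/g_h$. ∎

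### The algorithm

Start with $\Sigma$ empty and all masses equal to 1. Repeat the following phase until every pair is $J$-linked.

1. Give each pair $p$ that is not $J$-linked the weight $1/\operatorname{val}(p)$.
2. Apply Lemma 13 to these pairs.
3. Run the level-$h$ solver of Lemma 12 on the routed pairs.

Output $(\Sigma^{-1}\Sigma)^J$. By (F3), this schedule is feasible.

### Length of the schedule

Define
$$\Phi=\sum_{p\text{ not }J\text{-linked}}\frac1{\operatorname{val}(p)}.$$
Initially $\Phi M\le2k^2$. As long as some pair is not $J$-linked, we have $\Phi M\ge1$, because every value is at most $M$.

A phase multiplies $\Phi$ by at most $g_h^{-1/2}/8+1/g_h\le g_h^{-1/2}$, and it multiplies $M$ by at most $g_h^{1/4}$. So the number of phases is at most
$$1+\frac{4\log(2k^2)}{2^h\log\beta}.\tag{3}$$

Put $\lambda_B=1+\log k/\log B$. By the choice of $h$, we have $2^h\le\max\{1,2\log_\beta\Gamma\}$. Thus $2^h=O(\lambda_B)$ in both settings, and $2^h=O(\min\{\lambda_B,B\})$ in the integral setting.

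Each phase appends $O((h+1)2^hB)$ rounds. By (3), $\Sigma$ has length $O((h+1)B\lambda_B)$. The output therefore has length
$$O\big(B\,\lambda_B\,(h+1)^2\big).\tag{4}$$

### Choosing $B$, and running time

We have $L\le P\le2n$. Run the algorithm with both choices of $\Gamma$ for every integer $\beta$ from $10^4$ to $\max\{10^4,\lceil(4n)^{1/72}\rceil\}$. Abort a run if the flow problem in Lemma 5 is infeasible or if the number of phases exceeds (3). Every completed run gives a feasible schedule, and we return the shortest one.

The runs include an integral setting with $P\le B=O(P)$ and a fractional setting with $2L\le B=O(L)$. Neither of these two runs aborts.

In every run, $B=O(n)$ and $g_h\le\max\{\beta,k^2\}$. A level-$h$ solver makes $O(2^h)=O(\log 2k)$ recursive calls. The work in each call consists of polynomially many graph searches, flow computations and applications of the local lemma, together with an expected constant number of markings. None of the probability estimates depends on (H).

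Masses are powers of $\beta$. Weights are obtained by adding earlier weights and by multiplying them by ratios of masses, so they have polynomial bit length. The expected running time is therefore polynomial.

### Proof of Theorem 1

Apply (4) in the integral setting with $P\le B=O(P)$. Then $\lambda_B\le\lambda$ and $h+1=O(\log(2\min\{\lambda,P\}))$. This gives the stated length.

If $P>k$, then $\lambda\le2$ and the length is $O(P)$. If $P\le k$, then $\lambda\le2\log k/\log P$, and so
$$\lambda\log^2(2\min\{\lambda,P\})\le\lambda\,\log(2P)\,\log(2\lambda)=O(\log k\log\log k).$$
Since $P\le2\,\mathrm{OPT}$, this proves the ratio for multicast. The edges of the schedule form a subgraph whose poise is at most twice the schedule's length, which proves the ratio for minimum poise. ∎

### Proof of Theorem 2

Apply (4) in the fractional setting with $B=O(L)$. Here $\lambda_B=O(\log k)$ and $h+1=O(\log\log k)$. This bounds the length of the schedule, and hence also $P$, by $O(L\log k\,(\log\log k)^2)$.

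For the lower bound, take the complete graph $K_n$ with all $k=\binom n2$ pairs, and set $x_e=1/(n-1)$. To route from $s$ to $t$, choose $u\ne s$ uniformly. Use the edge $st$ if $u=t$, and the path $s,u,t$ otherwise. This shows $L\le3$. On the other hand, a subgraph of poise $P$ has degree and diameter at most $P$, so $n\le(P+1)^P$. Hence $P=\Omega(\log k/\log\log k)$. ∎

### A limit on poise-based bounds

As observed in [1], broadcasting from the root of a complete $d$-ary tree of depth $d$ takes $d^2$ rounds. Taking the root–leaf pairs as demands gives $k=d^d$ and $P=O(d)$. So $\mathrm{OPT}/P$ can be $\Omega(\log k/\log\log k)$, even on trees. Theorem 1 therefore determines the worst-case ratio between multicast time and poise up to a factor $O((\log\log k)^2)$.
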